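# Symplectomorphisms and anti-symplectic involutions of ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\omega)$ be a symplectic $S^2$-bundle over a surface of any genus. We prove that two anti-symplectic involutions of $M$ are symplectically isotopic if and only if they are smoothly isotopic, answering the question of Kim and Moon. We also prove the McDuff–Salamon symplectic isotopy conjecture for ruled surfaces, identify $B\mathrm{Symp}_0(M,\omega)$ with a moduli stack of holomorphic bundles, and show that every finite group of symplectic or anti-symplectic maps is compatible with a Kähler structure. The main tool is a Nakai–Moishezon criterion for arbitrary tame almost complex structures.

## 1. Introduction

A *symplectic ruled surface* is an $S^2$-bundle $\pi:M\to\Sigma$ over a closed connected oriented surface of genus $g$, with a symplectic form $\omega$ that is nondegenerate on the fibres. Let $\mathcal A(M,\omega)$ be the space of anti-symplectic involutions and $\mathrm{Inv}(M)$ the space of smooth involutions. A subscript $0$ on a group denotes its identity component.

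The symplectic isotopy conjecture for ruled surfaces [MS, §14.2, Problem 14] says that $\pi_0\mathrm{Symp}(M,\omega)\to\pi_0\mathrm{Diff}(M)$ is injective. Kim and Moon [KM] ask whether $\pi_0\mathcal A(M,\omega)\to\pi_0\mathrm{Inv}(M)$ is injective.

### Previous results

* The isotopy conjecture is known for $g=0$ (Gromov [Gr], Abreu–McDuff [AM]). McDuff [M1] proved it for $\Sigma\times S^2$ when the ratio $\mu$ of base area to fibre area exceeds $\lfloor g/2\rfloor$. Shevchishin–Smirnov [SS] proved it for the nontrivial bundle over $T^2$.
* For $g=0$ the homotopy type of $B\mathrm{Symp}$ is described in [AM, AGK]. For $g>0$, McDuff [M2, Question 2.5] asked whether the homotopy type of the group is constant on each interval $\mu\in(\ell,\ell+1]$. Partial results are in [M1, Bu].
* Kim and Moon settled their question for involutions of the monotone $S^2\times S^2$ that fix a sphere. For rational surfaces, Kharlamov–Shevchishin [KS] announced a deformation classification of anti-symplectic involutions and the existence of Kähler structures in the equivariantly minimal cases. The paper [dP] classifies homological actions and fixed sets on toric del Pezzo surfaces.

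### New results

**Theorem A.** *On every symplectic ruled surface, a symplectomorphism that is homotopic to the identity lies in $\mathrm{Symp}_0(M,\omega)$. In particular, the symplectic isotopy conjecture for ruled surfaces holds.*

**Theorem B.** *On every symplectic ruled surface, the map $\pi_0\mathcal A(M,\omega)\to\pi_0\mathrm{Inv}(M)$ is injective. More precisely, two anti-symplectic involutions that are conjugate by a diffeomorphism homotopic to the identity are conjugate by an element of $\mathrm{Symp}_0(M,\omega)$.*

Orient the fibres by $\omega$, orient $M$ by $\omega^2$, and orient $\Sigma$ compatibly. Let $F$ be the fibre class and put
$$a=[\omega],\qquad \lambda=a^2/a(F)^2 .$$
For the trivial bundle, $\lambda=2\mu$. By the classification in [LM], we have $\lambda>1$ on the nontrivial bundle over $S^2$, and on $S^2\times S^2$ we can choose the ruling so that $\lambda\ge2$. We always make this choice.

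Let $k_0$ be the least integer $\ge\lambda$ that is even if the bundle is trivial and odd otherwise. Put
$$\nu=g-1+k_0\ge1 .$$

Fix a complex structure $j$ on $\Sigma$ and write $M=\mathbb P(E)$, where $E$ is a smooth complex vector bundle of rank two. Let $\mathcal I_\lambda$ be the space of holomorphic structures on $E$, inducing a fixed one on $\det E$, in which every holomorphic line subbundle $L$ satisfies $2\deg L-\deg E<\lambda$. Let $\mathcal H$ be the identity component of the group of diffeomorphisms of $M$ that cover an automorphism of $(\Sigma,j)$ and are holomorphic on each fibre.

**Theorem C.** *There is a weak homotopy equivalence*
$$B\mathrm{Symp}_0(M,\omega)\simeq E\mathcal H\times_{\mathcal H}\mathcal I_\lambda .$$
*In particular, this homotopy type depends only on $g$ and $k_0$. For $g\ge2$ its rational Poincaré series is*
$$\frac{(1+t^3)^{2g}-t^{2\nu}(1+t)^{2g}}{(1-t^2)(1-t^4)} .$$
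*If $g\ge2$, the bundle is nontrivial and $\lambda\le1$, then $B\mathrm{Symp}_0(M,\omega)$ is weakly equivalent to the moduli space of stable rank two bundles with fixed determinant of odd degree, a closed manifold of dimension $6g-6$.*

Together with Theorem A, this answers McDuff's question affirmatively.

**Theorem D.** *Let a finite group $G$ act on $M$ with $h^*\omega=\mathrm{sgn}(h)\,\omega$ for a homomorphism $\mathrm{sgn}:G\to\{\pm1\}$. Then $\omega$ is Kähler for an integrable complex structure $I$ with $h_*I=\mathrm{sgn}(h)\,I$ for all $h\in G$.*

To my knowledge, Theorem A was open in every genus $g\ge2$, and Theorems B, C and D are new for $g\ge1$. In genus zero, Theorems B and D overlap with the announcement [KS].

### Method

Earlier approaches change the class of a taming form by inflation. This needs embedded holomorphic curves for non-generic $J$, which is the obstacle identified in [M1]. We use Sullivan's duality [Su] instead, with an intersection inequality that allows arbitrarily singular curves (§2). Related criteria appear in [Zh] and, for rational surfaces after perturbing $J$, in [KS].

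Our criterion shows that the space of symplectic forms in class $a$ adapted to the ruling is homotopy equivalent to an explicit open subset of an affine space (§3). We compare this subset with its integrable part one stratum at a time (§4), following an idea of [AGK]. The passage between forms, almost complex structures and rulings follows [M1].

### Quoted results

We identify $H_2$ with $H^2$. A *$J$-curve* is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. We use the standard theory of $J$-curves: positivity of intersections, adjunction, monotonicity of area and Gromov compactness. We also use the following two facts, which hold for **every** $\omega$-tame $J$ on a symplectic ruled surface.

**(F1)** The $J$-spheres in class $F$ are the fibres of a smooth fibration of $M$, which depends smoothly on $J$. See [M1, §4], [AM] and [LM].

**(F2)** Every rational class $x$ with $x^2>0$ and $x\cdot a>0$ is a nonnegative combination of classes of $J$-curves.

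For $g\ge1$, large integral multiples $y$ of $x$ have Gromov invariant $\pm(y\cdot F+1)^g\ne0$, by Taubes' theorem and wall crossing [Ta, LL]. Then (F2) follows from Gromov compactness; see also [M3, Zh]. For $g=0$, the class $x$ is a nonnegative combination of $F$ and a section class of square $0$ or $-1$, and both have nonzero Gromov invariant.

## 2. A Nakai–Moishezon criterion

**Theorem 2.1.** *Let $X$ be a closed connected 4-manifold with $b^+=1$, and let $J$ be tamed by a symplectic form $\omega_0$. Put*
$$\mathcal C=\{x\in H^2(X;\mathbb R):x^2>0,\ x\cdot[\omega_0]>0\}.$$
*Assume that every rational class in $\mathcal C$ is a nonnegative combination of classes of $J$-curves. Then a class $b\in\mathcal C$ contains a symplectic form taming $J$ if and only if $b\cdot C>0$ for every $J$-curve $C$ with $C^2<0$.*

Fix a $J$-Hermitian metric. Let $P_x=\{v\wedge Jv:|v|=1\}\subset\Lambda^2T_xX$, and let $P$ be the compact bundle with these fibres. A 2-form tames $J$ exactly when it is positive on $P$.

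For bivectors at $x$, write $\xi\cdot\eta=\mathrm{vol}(\xi\wedge\eta)$. Then $\zeta\cdot\zeta=|\zeta^+|^2-|\zeta^-|^2$, and this vanishes when $\zeta$ is decomposable. All elements of $P_x$ have the same self-dual part. So if $\xi\in P_x$, and $\eta$ is decomposable and within distance $\delta$ of $P_x$, then
$$2\,\xi\cdot\eta=-(\xi-\eta)\cdot(\xi-\eta)=|\xi-\eta|^2-2|(\xi-\eta)^+|^2\ \ge\ |\xi-\eta|^2-2\delta^2. \tag{1}$$
The argument depends on the error being quadratic in $\delta$. In this section $c$ and $K$ denote positive constants independent of $\varepsilon$, which may change from line to line.

**Lemma 2.2.** *Let $C$ be a $J$-curve, possibly singular. For small $\varepsilon>0$ there is a smooth closed 2-form $\tau_\varepsilon$, Poincaré dual to $C$, of the form*
$$\tau_\varepsilon(\xi)=\int\xi\cdot\eta\;dm_x(\eta),\qquad \xi\in\Lambda^2T_xX .$$
*Here $m_x$ is a positive measure on the decomposable bivectors at $x$, and:*

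1. *The mass of $m_x$ is at most $K\varepsilon^{-2}$. It is zero if $\mathrm{dist}(x,C)>K\varepsilon$, and at least $c\varepsilon^{-2}$ if $\mathrm{dist}(x,C)\le c\varepsilon$.*
2. *Every $\eta\in\operatorname{supp}m_x$ is within distance $K\varepsilon$, in the total space $\Lambda^2TX$, of a positive unit tangent bivector of $C$.*

*Proof.* Choose vector fields $V_1,\dots,V_N$ that span $TX$. For $v\in\mathbb R^N$, let $\Phi_v$ be the time-one flow of $\sum v_iV_i$. For each $y\in X$, the map $v\mapsto\Phi_v(y)$ is a submersion on a ball about $0$ whose radius is independent of $y$. Let $\rho_\varepsilon(v)=\varepsilon^{-N}\rho(v/\varepsilon)$, where $\rho$ is a smooth probability density supported in the unit ball, with $\rho(0)>0$.

Let $u:\tilde C\to X$ parametrize $C$. Integrate $\rho_\varepsilon\,dv$ along the fibres of the submersion $(z,v)\mapsto\Phi_v(u(z))$. This gives a smooth 2-form $\tau_\varepsilon$ with
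$$\int_X\beta\wedge\tau_\varepsilon=\iint\beta\big(\Phi_{v*}\xi_C(z)\big)\,dA(z)\,\rho_\varepsilon(v)\,dv$$
for all 2-forms $\beta$. Here $\xi_C$ is the unit tangent bivector of $C$ and $dA$ is area on $C$. The right side is an average of integrals over the cycles $\Phi_v(C)$, so $\tau_\varepsilon$ is closed and dual to $C$.

For each $z$, apply the coarea formula to $v\mapsto\Phi_v(u(z))$. This gives the stated formula, with $m_x$ carried by the bivectors $\Phi_{v*}\xi_C(z)$ for which $\Phi_v(u(z))=x$ and $|v|\le\varepsilon$. Both sides are continuous in $x$, so the formula holds at every point. This proves (2).

The mass of $m_x$ is $\int_Cp_\varepsilon(x,y)\,dA(y)$, where $p_\varepsilon(\cdot,y)$ is the density of the push-forward of $\rho_\varepsilon\,dv$ under $v\mapsto\Phi_v(y)$. This density is at most $K\varepsilon^{-4}$. It vanishes when $\mathrm{dist}(x,y)>K\varepsilon$ and is at least $c\varepsilon^{-4}$ when $\mathrm{dist}(x,y)\le2c\varepsilon$. By the monotonicity formula, the area of $C$ in a ball of small radius $r$ centred on $C$ lies between $cr^2$ and $Kr^2$. This proves (1). ∎

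Inequality (1) and the lemma give, for all $\xi\in P_x$,
$$\tau_\varepsilon(\xi)\ \ge\ \tfrac12\int|\xi-\eta|^2\,dm_x(\eta)-K\ \ge\ -K. \tag{2}$$

A *positive cycle* is a finite positive measure $T$ on $P$ with $\int d\beta\,dT=0$ for all 1-forms $\beta$. It has a class $[T]\in H_2(X;\mathbb R)$. For $Y\subset X$, we write $T|_Y$ for the part of $T$ lying over $Y$, and $T(Y)$ for its mass.

**Lemma 2.3.** *Let $T$ be a positive cycle and $C$ a $J$-curve.*

*(i) $T(\{x\})=0$ for every $x\in X$.*

*(ii) If $T(C)=0$, then $[T]\cdot C\ge0$.*

*(iii) $T|_C$ is a nonnegative constant multiple of integration over $C$.*

*Proof.* Let $\chi$ denote a cut-off function supported in the unit ball and equal to $1$ near $0$.

(i) In coordinates centred at $x$, take a 1-form $\beta$ with linear coefficients such that $d\beta=1$ on $P_x$. The forms $d(\chi(\cdot/\varepsilon)\beta)$ are uniformly bounded. As functions on $P$ they converge pointwise to the indicator function of $P_x$. Apply dominated convergence.

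(ii) By (2),
$$[T]\cdot C=\int\tau_\varepsilon\,dT\ge-K\,T\big(\{\mathrm{dist}(\cdot,C)\le K\varepsilon\}\big),$$
and the right side tends to $0$.

(iii) Near a smooth point of $C$, choose coordinates $(y,w)\in\mathbb R^2\times\mathbb R^2$ with $C=\{w=0\}$. Let $Q$ be a compact subset of the chart. Put $n(\xi)=|\iota_{dw_1}\xi|+|\iota_{dw_2}\xi|$. This function is locally Lipschitz, and over $C$ it vanishes exactly on the bivectors tangent to $C$.

For $x\in Q$, Lemma 2.2 gives $n\le K\varepsilon$ on $\operatorname{supp}m_x$. Hence $|\xi-\eta|^2\ge c\,n(\xi)^2-K\varepsilon^2$ for $\eta\in\operatorname{supp}m_x$. Inequality (2) and the mass bounds now give
$$\tau_\varepsilon(\xi)+K\ge c\,\varepsilon^{-2}n(\xi)^2\qquad\text{if }x\in Q,\ \mathrm{dist}(x,C)\le c\varepsilon .$$
The left side is nonnegative on all of $P$, and its $T$-integral is independent of $\varepsilon$. After rescaling $\varepsilon$ we obtain
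$$\int_{Q\cap\{|w|\le\varepsilon\}}n^2\,dT\le K\varepsilon^2. \tag{3}$$
In particular, $T|_C$ is concentrated on the bivectors $\xi_C$. We may therefore regard it as a measure on $C$.

Let $\beta$ be a 1-form supported in $Q$, and put $\chi_\varepsilon=\chi(w/\varepsilon)$. Then
$$0=\int\chi_\varepsilon\,d\beta\,dT+\int d\chi_\varepsilon\wedge\beta\,dT .$$
The second integrand is bounded by $Kn/\varepsilon$ and is supported in $\{0<|w|\le\varepsilon\}$. By (3) and Cauchy–Schwarz, its integral is at most $K\,T(\{0<|w|\le\varepsilon\})^{1/2}$ in absolute value. This tends to $0$. So $\int_Cd\beta(\xi_C)\,dT=0$ for all such $\beta$.

Thus the distribution $T|_C/dA$ has zero derivative and is locally constant. The smooth part of $C$ is connected, and its finite complement has no mass by (i). ∎

*Proof of Theorem 2.1.* The condition is clearly necessary. Suppose it holds. Since $b^+=1$, the cone $\overline{\mathcal C}$ is self-dual and $b$ is positive on $\overline{\mathcal C}\setminus\{0\}$. Curves of nonnegative square lie in $\overline{\mathcal C}\setminus\{0\}$, so $b$ is positive on all $J$-curves.

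Suppose that no closed form in class $b$ is positive on $P$. These forms then give an affine subspace of $C^0(P)$ that misses the open cone of positive functions. By the Hahn–Banach theorem there is a positive cycle $T\ne0$ with $b\cdot[T]\le0$.

Distinct curves meet in finite sets, which have no $T$-mass. So only countably many curves $C_i$ have positive mass. By Lemma 2.3(iii),
$$T=\sum_it_i\,C_i+T',\qquad t_i>0,$$
where the sum converges in mass and $T'$ is a positive cycle that gives no mass to any curve.

By Lemma 2.3(ii), $[T']$ is nonnegative on every curve. By hypothesis it is then nonnegative on $\mathcal C$, so $[T']\in\overline{\mathcal C}$. If $T'\ne0$, then $\int\omega_0\,dT'>0$, so $[T']\ne0$ and $b\cdot[T']>0$. Since also $b\cdot C_i>0$ and $T\neq0$, we get $b\cdot[T]>0$. This is a contradiction. ∎

## 3. Fibred almost complex structures

Return to the ruled surface $M$. Let $S_0$ be the rational class with $S_0^2=0$ and $S_0\cdot F=1$. Then
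$$a=a(F)\big(S_0+\tfrac\lambda2F\big),\qquad K_M=-2S_0+(2g-2)F .$$
A section of square $n$ has class $S_0+\frac n2F$, and $n\equiv k_0\pmod 2$.

Let $\mathcal J$ be the space of almost complex structures on $M=\mathbb P(E)$ that are standard on each fibre and make $\pi$ holomorphic. It is an affine Fréchet space, modelled on the antilinear bundle maps $\pi^*T\Sigma\to T^vM$, where $T^vM=\ker d\pi$.

The holomorphic structures on $E$ with fixed determinant form a closed affine subspace $\mathcal I\subset\mathcal J$. It is modelled on $\Omega^{0,1}(\Sigma;\mathfrak{sl}E)$, where $\mathfrak{sl}E$ is viewed as the bundle of holomorphic vector fields on the fibres. Intrinsically, $\mathcal I$ consists of the structures induced by $PGL_2(\mathbb C)$-connections.

For real $r>0$, put
$$\mathcal J_r=\{J\in\mathcal J:\text{ no $J$-holomorphic section has square}\le-r\},\qquad \mathcal I_r=\mathcal I\cap\mathcal J_r .$$
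A line subbundle $L$ gives a section of square $\deg E-2\deg L$, so this agrees with the earlier definition of $\mathcal I_\lambda$. Note that $\mathcal J_\lambda=\mathcal J_{k_0}$.

**Proposition 3.1.** *Each $J\in\mathcal J$ has at most one curve of negative square, and such a curve is a section. The structure $J$ is tamed by a form in class $S_0+\frac r2F$ if and only if $J\in\mathcal J_r$. The sets $\mathcal J_r$ are open and exhaust $\mathcal J$.*

*Proof.* Let $C$ be a $J$-curve other than a fibre, of class $pS_0+qF$. Its normalization $\tilde C$ is a branched cover of $\Sigma$ of degree $p\ge1$. Adjunction and Riemann–Hurwitz give
$$2q(p-1)+p(2g-2)=C^2+K_M\cdot C\ \ge\ 2g(\tilde C)-2\ \ge\ p(2g-2).$$
So either $p=1$ and $C$ is a section, or $C^2=2pq\ge0$. Two distinct holomorphic sections satisfy $0\le S\cdot S'=(S^2+S'^2)/2$, so at most one is negative.

The structure $J$ is tamed by $\omega+N\pi^*\omega_\Sigma$, where $\omega_\Sigma$ is an area form and $N$ is large. By (F2) for this form, Theorem 2.1 applies. Since $(S_0+\frac r2F)\cdot S=(r+S^2)/2$ for a section $S$, the second claim follows. The third follows because taming is an open condition and every $J\in\mathcal J$ is tamed. ∎

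Call an action of a finite group $G$ with a homomorphism $\mathrm{sgn}:G\to\{\pm1\}$ *fibred* if it preserves the ruling and each $h\in G$ multiplies the orientations of both base and fibres by $\mathrm{sgn}(h)$. A *fibred real structure* is an involution that preserves the ruling and reverses both orientations.

Given a fibred action, we take $j$ and the fibrewise complex structure from $G$-invariant metrics. Then $h\cdot J=\mathrm{sgn}(h)h_*J$ is an affine action on $\mathcal J$ that preserves $\mathcal I$ and each $\mathcal J_r$.

Let $\mathcal S$ be the space of symplectic forms in class $a$ that are positive on the fibres. The group acts on it by $h\cdot\omega'=\mathrm{sgn}(h)h_*\omega'$. A superscript $G$ denotes the fixed set, and the trivial group is allowed. By Moser's argument with averaged primitives, a smooth path in $\mathcal S^G$ is induced by an isotopy that commutes with $G$.

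**Corollary 3.2.** *Let $\mathcal P=\{(\omega',J)\in\mathcal S\times\mathcal J:\omega'\text{ tames }J\}$. Both projections*
$$\mathcal S^G\longleftarrow\mathcal P^G\longrightarrow\mathcal J_\lambda^G$$
*are homotopy equivalences.*

*Proof.* A form $\omega'\in\mathcal S$ tames the element of $\mathcal J$ that preserves the $\omega'$-orthogonal complement of $T^vM$. By this remark, Proposition 3.1 and averaging, both projections are onto. Their fibres are convex and taming is an open condition. A partition of unity therefore gives a section of each projection, and $\mathcal P^G$ deforms linearly onto that section. ∎

## 4. Comparison with integrable structures

Fix a fibred action. For an integer $k\ge1$, let $Z_k=\mathcal J_{k+1}\setminus\mathcal J_k$. This set is closed in $\mathcal J_{k+1}$. It consists of the $J$ that have a holomorphic section $s_J$ of square $-k$, and this section is unique.

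**Lemma 4.1.**

*(a) The inclusion $Z_k^G\cap\mathcal I\to Z_k^G$ is a homotopy equivalence.*

*(b) Let $J_0\in Z_k^G$. There is a finite-dimensional space $W$ of directions of $\mathcal I^G$ such that*
$$Z_k^G\times W\to\mathcal J^G,\qquad(J,w)\mapsto J+w,$$
*is a homeomorphism between neighbourhoods of $(J_0,0)$ and $J_0$, under which $Z_k^G$ corresponds to $\{w=0\}$.*

*(c) If $G$ is trivial, then $\dim W=2(g-1+k)$. If $G$ is generated by a fibred real structure, then $\dim W=g-1+k$.*

*Proof.* We first check that $J\mapsto s_J$ is continuous on $Z_k$. Let $J_n\to J$ in $Z_k$. Any Gromov limit of the $s_{J_n}$ consists of $m\ge0$ fibres and a section of square $-k-2m$. By uniqueness of the negative section, $m=0$ and $s_{J_n}\to s_J$ smoothly.

For a smooth section $s$ and a direction $\alpha$ of $\mathcal J$,
$$\bar\partial_{J+\alpha}s=\bar\partial_Js+\tfrac12\,\alpha(s)\circ j\ \in\ \Omega^{0,1}(\Sigma;s^*T^vM). \tag{4}$$
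The evaluation map $\mathfrak{sl}E\to s^*T^vM$ is onto. A Hermitian metric gives a right inverse that depends continuously on $s$.

(a) By (4), we can choose $I_s\in\mathcal I$, continuously in $s$, so that $s$ is $I_s$-holomorphic. For $G$-invariant $s$, we average to get $I_s\in\mathcal I^G$. If $J\in Z_k^G$, then $s_J$ is invariant by uniqueness. It remains holomorphic along the segment $(1-t)J+tI_{s_J}$. This homotopy is a deformation retraction of both spaces onto the same subspace.

(b) Put $s_0=s_{J_0}$. The linearization $D$ of $\bar\partial_{J_0}$ at $s_0$ is a real Cauchy–Riemann operator on a line bundle of degree $-k$. It is injective, because the zeros of a nonzero solution count positively. By Riemann–Roch its cokernel has dimension $2(g-1+k)$.

By (4), the directions of $\mathcal I$ map equivariantly onto $\operatorname{coker}D$. Choose a $G$-invariant subspace $W_1$ that maps isomorphically onto it. Consider the equation
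$$\bar\partial_{J-w}\,s=0,\qquad w\in W_1,$$
for sections $s$ of Sobolev class $W^{1,p}$, $p>2$. Its derivative in $(s,w)$ at $(J_0,s_0,0)$ is invertible. By the implicit function theorem with parameters, each $J$ near $J_0$ has a unique solution $(s,\kappa(J))$ near $(s_0,0)$. The map $\kappa$ is continuous, and $s$ is smooth by elliptic regularity.

Uniqueness shows that $\kappa$ is equivariant and that $\kappa(J+w)=\kappa(J)+w$ for small $w\in W_1$. Continuity of $s_J$ shows that $Z_k=\kappa^{-1}(0)$ near $J_0$. So $J\mapsto(J-\kappa(J),\kappa(J))$ is the required local inverse, with $W=W_1^G$.

(c) Only the real case remains. There $-\dim W$ is the index of $D$ on invariant sections. We may deform $D$ equivariantly to its complex linear part. Multiplication by $i$ then exchanges invariant and anti-invariant sections, so this index is half the index of $D$. ∎

By (b), $Z_k^G$ is locally flat of finite codimension in $\mathcal J_{k+1}^G$. Since $W$ is parallel to $\mathcal I^G$, the same charts restrict to charts for $Z_k^G\cap\mathcal I$ in $\mathcal I_{k+1}^G$, with the same normal factor. All these spaces are metrizable and locally contractible, so the Thom isomorphism and general position apply.

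**Proposition 4.2.** *The inclusion $\mathcal I_\lambda^G\to\mathcal J_\lambda^G$ is an isomorphism on integral homology. In particular, it is a bijection on $\pi_0$.*

*Proof.* We omit the superscript $G$. The Thom isomorphism identifies the cohomology of $(\mathcal J_{k+1},\mathcal J_k)$ with that of $Z_k$, shifted on each component by the codimension and twisted by the normal orientation system. It identifies the cohomology of $(\mathcal I_{k+1},\mathcal I_k)$ with that of $Z_k\cap\mathcal I$ in the same way, compatibly with restriction.

By Lemma 4.1(a), the inclusion $(\mathcal I_{k+1},\mathcal I_k)\to(\mathcal J_{k+1},\mathcal J_k)$ is therefore an isomorphism on cohomology with all constant coefficients, and hence on homology. Equivalently,
$$H_*(\mathcal J_k,\mathcal I_k)\to H_*(\mathcal J_{k+1},\mathcal I_{k+1})$$
is an isomorphism for every $k\geq 1$. The direct limit is $H_*(\mathcal J,\mathcal I)$. It vanishes because both spaces are nonempty and affine. ∎

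We have $\nu=1$ in exactly two cases:

* **(E0)** the monotone $S^2\times S^2$;
* **(E1)** the nontrivial bundle over $T^2$ with $\lambda\le1$.

In these cases we need the following classical description of $\mathcal I_\lambda$.

**Lemma 4.3.** *If $\nu=1$, then $\mathcal H$ acts transitively on $\mathcal I_\lambda$, and an orbit map $\mathcal H\to\mathcal I_\lambda$ is a fibre bundle with connected fibre.*

*In case (E0), the complex surface is $\mathbb P^1\times\mathbb P^1$ and the stabilizer is $PGL_2(\mathbb C)^2$.*

*In case (E1), the surface is $\mathrm{Sym}^2Y$, where $Y=(\Sigma,j)$. Each of its holomorphic or antiholomorphic automorphisms is induced by one of $Y$, and the stabilizer is the group of translations of $Y$.*

*Proof.* In case (E0), Grothendieck's theorem shows that the holomorphic $\mathbb P^1$-bundle is trivial. In case (E1), $\mathcal I_\lambda$ consists of the stable bundles of odd degree with fixed determinant. By Atiyah [At] these are all isomorphic, and their projectivization is $\mathrm{Sym}^2Y$, ruled by the sum map.

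In both cases the connected group of sections of $SL(E)$ therefore acts transitively. Since $H^1(\Sigma;\mathfrak{sl}E)=0$, the implicit function theorem gives local sections of the orbit map.

It remains to find the automorphisms in case (E1). Because $E$ is simple, the automorphisms of $\mathbb P(E)$ over the identity inject into the group of line bundles of order at most two. So there are at most four, and translations by the 2-torsion points of $Y$ give all of them. Finally, each holomorphic or antiholomorphic automorphism $z\mapsto Az+b$ of the base is covered by the map of $\mathrm{Sym}^2Y$ induced by $z\mapsto Az+b/2$. ∎

**Proposition 4.4.**

*(a) The space $\mathcal J_\lambda$ is connected, the orbit map $\pi_1\mathcal H\to\pi_1\mathcal J_\lambda$ is onto, and $\mathcal I_\lambda\to\mathcal J_\lambda$ is a weak homotopy equivalence.*

*(b) If $R$ is a fibred real structure, then $\mathcal S^R$ is nonempty. It is connected if $\nu\ge2$.*

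*Proof.* If $Z\subset U$ is closed and locally flat of codimension $n$, then $(U,U\setminus Z)$ is $(n-1)$-connected by general position. We apply this to $Z_k$ for all $k\ge k_0$ and pass to the limit.

In (b) all codimensions are at least $\nu$. Since $\mathcal J^R$ is contractible, the claim follows from Corollary 3.2.

In (a) all codimensions are at least $2\nu$, so $\mathcal J_\lambda$ and $\mathcal I_\lambda$ are connected. If $\nu\ge2$, both are simply connected, and Proposition 4.2 and Whitehead's theorem finish the proof.

Let $\nu=1$. Then $\mathcal J_{k_0+1}$ is simply connected, so $\pi_1\mathcal J_\lambda$ is normally generated by the meridians of the components of $Z_{k_0}$. By Lemma 4.1, each meridian is freely homotopic to a loop in $\mathcal I_\lambda$. By Lemma 4.3, $\pi_1\mathcal H\to\pi_1\mathcal I_\lambda$ is onto.

In any $\mathcal H$-space, loops that come from $\pi_1\mathcal H$ are central and act trivially on the higher homotopy groups. Hence $\pi_1\mathcal H\to\pi_1\mathcal J_\lambda$ is onto, and both $\mathcal I_\lambda$ and $\mathcal J_\lambda$ are simple spaces. A homology equivalence of simple spaces is a weak equivalence. ∎

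The condition $\nu\ge2$ in (b) is needed, since walls of codimension one occur when $\nu=1$. Compare Smirnov's examples on the monotone $S^2\times S^2$ [Sm].

## 5. Proofs of Theorems A and C

Let $\mathcal D$ be the group of diffeomorphisms that preserve the ruling and the orientations of base and fibres. By the theorems of Smale and Earle–Eells [EE], applied to the fibre and to the base, $\mathcal H\to\mathcal D_0$ is a weak equivalence. Put
$$\mathcal X=\{\phi\in\mathrm{Diff}(M):\phi_*=\mathrm{id}\text{ on }H_2(M),\ \phi^*\omega\in\mathcal S\},$$
and let $\mathcal X_0$ be the component of the identity.

**Lemma 5.1.** *The inclusion $\mathcal D\to\mathcal X$ is a weak homotopy equivalence.*

*Proof.* Let $\mathcal F_0$ be the given ruling, and fix a Riemannian metric. A ruling $\mathcal F$ by $\omega$-symplectic spheres in class $F$ determines a compatible structure $J(\mathcal F)$: rotate positively by $90^\circ$ in $T\mathcal F$ and in its $\omega$-orthogonal complement. The ruling that (F1) assigns to $J(\mathcal F)$ is $\mathcal F$.

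Let $\phi_z$, $z\in D^n$, be a smooth family in $\mathcal X$ with boundary in $\mathcal D$. The space of compatible structures is contractible. So we can deform the family $J(\phi_z\mathcal F_0)$, relative to $\partial D^n$, to the constant family $J(\mathcal F_0)$. By (F1) this gives a smooth family of rulings $\mathcal F_{z,t}$ from $\phi_z\mathcal F_0$ to $\mathcal F_0$, constant for $z\in\partial D^n$.

Lift $\partial_t$ first to the family of leaf spaces and then to $D^n\times[0,1]\times M$. Its flow gives diffeomorphisms $\psi_{z,t}$ with $\psi_{z,0}=\mathrm{id}$ and $\psi_{z,t}\mathcal F_{z,0}=\mathcal F_{z,t}$. Then $\psi_{z,t}\phi_z$ deforms the family within $\mathcal X$ into $\mathcal D$, and keeps its boundary in $\mathcal D$. ∎

The next lemma and §7 use two tools. The first is the classical fact [Ha] that the inclusion of $SO(3)$ in the connected space $\mathrm{Map}_1(S^2)$ of degree one self-maps is an isomorphism on $\pi_1$.

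The second is a *straightening* construction for $g\ge1$. Give $\Sigma$ a flat or hyperbolic metric and choose a connection on $\pi$. Let $\phi_t$ be a homotopy from the identity to a map $\phi:M\to M$. The track $s\mapsto\pi\phi_s(x)$, $0\le s\le t$, is homotopic relative to its endpoints to a unique geodesic. Let $\hat\phi_t(x)$ be the parallel transport of $\phi_t(x)$ back along this geodesic. Then $\hat\phi_t$ is a fibre homotopy from the identity to $\hat\phi_1$.

**Lemma 5.2.**

*(a) Let $\gamma\in\mathcal D$ cover the identity. If $\gamma$ is fibre homotopic to the identity over the 1-skeleton of a cell decomposition of $\Sigma$, then $\gamma\in\mathcal D_0$.*

*(b) If $\phi\in\mathcal D$ is homotopic to the identity, then $\phi\in\mathcal D_0$.*

*Proof.* (a) We have $\mathrm{Diff}^+(S^2)\simeq SO(3)$. By injectivity on $\pi_1$, we can isotope $\gamma$ to the identity over the 1-skeleton. There is no obstruction on the 2-cells, since $\pi_2SO(3)=0$.

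(b) The induced diffeomorphism of $\Sigma$ is homotopic to the identity, and hence isotopic to it. After composing with an element of $\mathcal D_0$, we may assume that $\phi$ covers the identity. For $g=0$, apply (a) with a point as the 1-skeleton.

For $g\ge1$, the tracks of the homotopy are now loops that are central in $\pi_1\Sigma$. They are contractible if $g\ge2$. If $g=1$, we make them contractible by composing with a path in $\mathcal D_0$ that lifts a loop of translations. Then $\hat\phi_1=\phi$, and (a) applies. ∎

*Proof of Theorem A.* The equivalences in Corollary 3.2 for the trivial group are $\mathcal H$-equivariant. So Proposition 4.4(a) shows that $\mathcal S$ is connected and that $\pi_1\mathcal H\to\pi_1\mathcal S$ is onto.

By Moser's argument, the map $\mathcal X_0\to\mathcal S$, $\phi\mapsto\phi^*\omega$, is a principal bundle with group $\mathrm{Symp}(M,\omega)\cap\mathcal X_0$. It is onto on $\pi_1$ because $\mathcal H\subset\mathcal X_0$. Its fibre is therefore connected:
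$$\mathrm{Symp}(M,\omega)\cap\mathcal X_0=\mathrm{Symp}_0(M,\omega). \tag{5}$$

A symplectomorphism homotopic to the identity lies in $\mathcal X$. By Lemma 5.1 it is joined in $\mathcal X$ to an element of $\mathcal D$, and this element lies in $\mathcal D_0$ by Lemma 5.2(b). So the symplectomorphism lies in $\mathcal X_0$, and (5) applies. ∎

*Proof of Theorem C.* By Lemma 5.1, $\mathcal H\to\mathcal X_0$ is a weak equivalence. So $E\mathcal H\times_{\mathcal H}\mathcal X_0$ is weakly contractible. By (5), it is a principal $\mathrm{Symp}_0$-bundle over $E\mathcal H\times_{\mathcal H}\mathcal S$. The equivariant weak equivalences
$$\mathcal S\leftarrow\mathcal P\to\mathcal J_\lambda\leftarrow\mathcal I_\lambda$$
now give the first statement.

For $g\ge2$, we have $\mathcal H=\Gamma(SL(E))/\{\pm1\}$, and the remaining statements follow from Atiyah–Bott [AB]. The space $B\mathcal H$ has rational Poincaré series $(1+t^3)^{2g}/((1-t^2)(1-t^4))$. The nonempty sets $Z_k\cap\mathcal I$ are the unstable Harder–Narasimhan strata. They have codimension $2(g-1+k)$ and equivariant Poincaré series $(1+t)^{2g}/(1-t^2)$, and the stratification is equivariantly perfect. Subtracting the contributions of $k=k_0,k_0+2,\dots$ gives the formula.

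If $k_0=1$, then $\mathcal I_\lambda$ is the stable locus, which is a principal $\mathcal H$-bundle over the moduli space. ∎

## 6. Proof of Theorem D

Let $G$ act as in Theorem D. For $h\in G$, the isometry $\mathrm{sgn}(h)h_*$ of $H_2(M)$ fixes $a$. So it either fixes $F$ or exchanges $F$ with the other primitive class of square zero and positive area.

An exchange is impossible for $g\ge1$, where only the multiples of $F$ are spherical. For $g=0$, the other class is $S_0$ on the trivial bundle and $2S_0$ on the nontrivial one. Comparing areas shows that an exchange can occur only in case (E0).

**Lemma 6.1.** *If no exchange occurs, there is $\phi\in\mathrm{Diff}_0(M)$ such that the action of $\phi^{-1}G\phi$ is fibred and $\phi^*\omega\in\mathcal S^G$ for this action.*

*Proof.* An invariant metric gives a compatible $J$ with $h_*J=\mathrm{sgn}(h)J$. The ruling of $J$ is $G$-invariant. Join $J(\mathcal F_0)$ to $J$ by a path, and trivialize the resulting family of rulings as in Lemma 5.1. ∎

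Suppose first that no exchange occurs. We may then assume that the action is fibred and $\omega\in\mathcal S^G$. By Corollary 3.2 and Proposition 4.2, $\omega$ is joined in $\mathcal S^G$ to a form that tames some $I\in\mathcal I^G_\lambda$.

By the classical Nakai criterion, $S_0+\frac r2F$ is ample on $(M,I)$ for all rational $r$ near $\lambda$. So $a$ is a Kähler class, and averaging gives a Kähler form $\omega'\in\mathcal S^G$. The forms taming $I$ make up a convex set, so $\omega$ is joined to $\omega'$ in $\mathcal S^G$. The equivariant Moser isotopy carries $I$ to the required complex structure.

Now suppose that an exchange occurs. Choose $J$ as in Lemma 6.1. Gromov's two transverse foliations [Gr; KM, §2.1] identify $M$ with the product $M_1\times M_2$ of their leaf spaces, and $G$ acts on $M_1\sqcup M_2$. Choose an invariant metric on $M_1\sqcup M_2$ that gives each sphere area $a(F)$.

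The product Kähler structure $(I,\omega')$ is $G$-invariant up to $\mathrm{sgn}$, and $[\omega']=a$. Since $\omega$ is positive on both foliations, $\omega\wedge\omega'>0$. So the segment from $\omega$ to $\omega'$ consists of symplectic forms, and the equivariant Moser argument applies again. ∎

## 7. Proof of Theorem B

Let $\rho$ be a reflection of $S^2$ and $\iota$ the antipodal map. The four involutions
$$\rho\times\rho,\qquad\rho\times\iota,\qquad\iota\times\rho,\qquad\iota\times\iota \tag{6}$$
of $S^2\times S^2$ are pairwise non-conjugate by diffeomorphisms that act trivially on homology. Indeed, only the first has fixed points. For the other three, ask which factor classes are represented by equivariant maps from $(S^2,\iota)$. Since odd maps have odd degree, the answers are: only the second factor, only the first, and neither.

**Proposition 7.1.** *Let $R_0,R_1$ be fibred real structures with $\phi R_0=R_1\phi$, where $\phi$ is a diffeomorphism homotopic to the identity. Then $R_0$ and $R_1$ are conjugate under $\mathcal D_0$.*

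*Proof.* Each $R_i$ preserves a family of round metrics on the fibres. To see this, choose an invariant fibrewise conformal structure. The unit round metrics in a conformal class form a hyperbolic 3-space, so we can take the midpoint of any such family and its image under $R_i$. Thus $(M,R_i)$ is the sphere bundle of an equivariant Euclidean bundle of rank three. Let $c_i$ be the induced involution of $\Sigma$.

**Genus zero.** Here $\mathcal D=\mathcal D_0$, and $c_i$ is conjugate to $\iota$ or $\rho$. Over $\iota$, the equivariant bundle is a rank three bundle on $\mathbb RP^2$ with $w_1\ne0$. There are two of these. Over $\rho$, trivialize the bundle on a hemisphere. It is then determined by a loop in the space $\{-1\}\sqcup\mathbb RP^2$ of orientation-reversing orthogonal involutions. This gives at most three more.

An isomorphism can be made to preserve the fibre orientation by composing with $-1$. So there are at most five classes in total. One occurs on the nontrivial bundle, by complex conjugation on the Hirzebruch surface $\mathbb F_1$. The other four are therefore those in (6), and the proposition follows.

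Now let $g\ge1$. Fix a homotopy from the identity to $\phi$. Let $\ell_x$ be the geodesic from $\pi(x)$ to $\pi\phi(x)$ that is homotopic to the track of $x$. We may conjugate either $R_i$ by an element of $\mathcal D_0$, changing $\phi$ and the homotopy accordingly.

**Step 1. We can arrange that $c_0=c_1=c$ is an isometry and that $\ell_{R_0x}=c\,\ell_x$.**

Suppose $g\ge2$. The involutions $c_0$ and $c_1$ are homotopic. Choose a $c_i$-invariant hyperbolic metric for each $i$. The unique harmonic map between these metrics that is homotopic to the identity is a diffeomorphism [SY]. By uniqueness it conjugates $c_0$ to $c_1$. So we may assume $c_0=c_1=c$.

Now $x\mapsto\ell_x$ and $x\mapsto c\,\ell_{R_0x}$ are two geodesic homotopies from $\pi$ to $\pi\phi$. They differ by a central element of $\pi_1\Sigma$, so they coincide.

Suppose $g=1$. By uniformization we may assume that $\Sigma=\mathbb R^2/\mathbb Z^2$ and $c_i(z)=Az+b_i$, with the same linear part $A$. The homotopy determines a map $u:M\to\mathbb R^2$ with $\ell_x(t)=\pi(x)+tu(x)$. The relation $\pi\phi R_0=c_1\pi\phi$ shows that $u\circ R_0-Au$ is a constant $v\equiv b_1-b_0\pmod{\mathbb Z^2}$.

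Conjugating $R_1$ by a lift of a translation adds an arbitrary constant to $u$. So we may assume that $u(x_0)+u(R_0x_0)=0$ for some $x_0$. Then
$$2v=(1-A)\big(u(x_0)+u(R_0x_0)\big)=0 .$$
This gives $c_0=c_1$ and $\ell_{R_0x}=c\,\ell_x$.

**Step 2. Straightening.**

Straighten $\phi$ using an $R_1$-invariant connection, and put $f=\hat\phi_1$. This map covers the identity and is fibre homotopic to the identity. By Step 1, it satisfies $fR_0=R_1f$ and is equivariantly homotopic to $\phi$. In particular, it restricts to a homotopy equivalence $\mathrm{Fix}R_0\to\mathrm{Fix}R_1$.

These fixed sets are circle bundles over unions of components of $\mathrm{Fix}\,c$. So over each point of $\mathrm{Fix}\,c$ there are two possibilities. Either both $R_i$ are antipodal, or both are reflections and $f$ has degree $\pm1$ between their fixed circles.

**Step 3. Replacing $f$ by an equivariant fibrewise isometry $\gamma$.**

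Use the $R_0$-invariant round metrics on the source and the $R_1$-invariant ones on the target. Lift a triangulation of $\Sigma/c$ to $\Sigma$. For each pair of simplices exchanged by $c$, we work on one and extend by equivariance.

*Vertices.* We deform $f$ by an equivariant fibre homotopy so that it is an isometry over each vertex. Over a free vertex, this is possible because $f$ has degree one.

Over a fixed vertex, choose an equivariant isometry of degree one. In the reflection case, choose it to have the same degree as $f$ on the fixed circle. Then deform $f$ equivariantly so that it agrees with this isometry on an equator. In the reflection case we use the fixed circle, and in the antipodal case we use $\pi_1S^2=0$. On one hemisphere the two maps now differ by some $n\in\pi_2S^2$. By symmetry their degrees differ by $2n$. So $n=0$, and the maps are equivariantly homotopic.

*Edges.* Over an edge, $f$ is a path in $\mathrm{Map}_1(S^2)$ with endpoints in $SO(3)$. Let $\gamma$ be a path in $SO(3)$ that is homotopic to it relative to the endpoints.

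Over a fixed edge we trivialize equivariantly, and $\gamma$ must lie in the centralizer $\Gamma\subset SO(3)$ of the fibre involution. This group is $SO(3)$ or $O(2)$. The endpoints lie in the same component of $\Gamma$, because the degree on the fixed circle is constant along the edge. Since $\pi_1\Gamma\to\pi_1SO(3)$ is onto, $\gamma$ can be chosen in $\Gamma$.

*Triangles.* On the boundary of a triangle, $\gamma$ is homotopic to $f$. So it is contractible in $\mathrm{Map}_1(S^2)$, and hence in $SO(3)$. It therefore extends over the triangle.

After equivariant smoothing, we have $\gamma\in\mathcal D$ with $\gamma R_0=R_1\gamma$. Over the 1-skeleton, $\gamma$ is fibre homotopic to $f$, and so to the identity. By Lemma 5.2(a), $\gamma\in\mathcal D_0$. ∎

**Proposition 7.2.** *Let $R$ be a fibred real structure, and let $\omega_0,\omega_1\in\mathcal S^R$. There is $\theta\in\mathrm{Diff}_0(M)$ that commutes with $R$ and satisfies $\theta^*\omega_1=\omega_0$.*

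*Proof.* For $\nu\ge2$, this follows from Proposition 4.4(b) and Moser's argument.

Let $\nu=1$. By Corollary 3.2, Proposition 4.2 and Moser's argument, we may assume that $\omega_i$ tames some $I_i\in\mathcal I_\lambda^R$. It suffices to find $\delta\in\mathcal H$ that commutes with $R$ and satisfies $\delta_*I_0=I_1$. For then $\omega_0$ and $\delta^*\omega_1$ both tame $I_0$, and Moser's argument applies to the segment between them.

By Lemma 4.3, there is $\gamma\in\mathcal H$ with $\gamma_*I_0=I_1$. Both $R$ and $R'=\gamma^{-1}R\gamma$ are antiholomorphic involutions of $(M,I_0)$. We claim that $t^{-1}R't=R$ for some $t$ in the stabilizer of $I_0$. Then $\delta=\gamma t$ is as required.

In case (E0), each of $R$ and $R'$ is conjugate under $PGL_2(\mathbb C)^2$ to one of the involutions (6). It is the same one for both, since $\gamma$ acts trivially on homology.

In case (E1), $R$ and $R'$ are induced by antiholomorphic involutions $\sigma,\sigma'$ of $Y$. These have the same linear part, since $R$ and $R'$ are homotopic. If the linear part exchanges two generators of the lattice, there is only one such involution up to conjugation by translations. Otherwise there are two: one is free, and the other has two fixed circles.

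The fixed set of the involution induced by $\sigma$ is
$$\{\{p,\sigma p\}:p\in Y\}\ \cup\ \mathrm{Sym}^2(\mathrm{Fix}\,\sigma).$$
It is connected if $\sigma$ is free. It is disconnected if $\sigma$ has two fixed circles, because their product is a separate component. Since $\mathrm{Fix}R\cong\mathrm{Fix}R'$, the involutions $\sigma$ and $\sigma'$ are conjugate by a translation. This proves the claim. ∎

*Proof of Theorem B.* By Palais' rigidity theorem [Pa], involutions in the same component of $\mathrm{Inv}(M)$ are conjugate under $\mathrm{Diff}_0(M)$. So it suffices to prove the second statement. Let $R_0,R_1\in\mathcal A(M,\omega)$ be conjugate by a diffeomorphism homotopic to the identity. They have the same action on homology.

If they exchange the two rulings of the monotone $S^2\times S^2$, then both fix spheres, and they are Hamiltonian conjugate by [KM, Lemma 2.1 and Main Theorem].

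Otherwise Lemma 6.1 gives $\phi_i\in\mathrm{Diff}_0(M)$ such that $\phi_i^{-1}R_i\phi_i$ is fibred and $\phi_i^*\omega\in\mathcal S$. By Proposition 7.1, after composing $\phi_1$ with an element of $\mathcal D_0$, both conjugates equal one involution $R$. Apply Proposition 7.2 to $\omega_i=\phi_i^*\omega$, and put
$$\psi=\phi_1\,\theta\,\phi_0^{-1}.$$
Then $\psi^*\omega=\omega$, $\psi R_0=R_1\psi$, and $\psi\in\mathrm{Diff}_0(M)$. By Theorem A, $\psi\in\mathrm{Symp}_0(M,\omega)$. ∎

**Corollary 7.3.** *The set $\pi_0\mathcal A(M,\omega)$ is in bijection with the set of $\mathcal D_0$-conjugacy classes of fibred real structures, apart from one additional class on the monotone $S^2\times S^2$. In particular, the number of anti-symplectic involutions up to Hamiltonian conjugacy is five on the monotone $S^2\times S^2$, four on every other $S^2\times S^2$, and one on $\mathbb CP^2\#\overline{\mathbb CP}{}^2$.*

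*Proof.* For a fibred real structure $R$, the space $\mathcal S^R$ is nonempty by Proposition 4.4(b). Since $\mathcal S$ is connected, Moser's argument shows that a $\mathrm{Diff}_0$-conjugate of $R$ is anti-symplectic for $\omega$. The bijection now follows from Lemma 6.1, Proposition 7.1 and Theorem B. The counts come from the genus zero part of Proposition 7.1, where $\mathrm{Symp}_0=\mathrm{Ham}$. ∎
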